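# Primes of the form $n^2+h$ for almost all $h\le X^{5/16+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula for the number of primes $n^2+h\le X$, and cancellation in $\sum\mu(n^2+h)$, for almost all $h\le X^{5/16+\varepsilon}$. Both statements were previously known for almost all $h\le X^{1/2-o(1)}$, and a lower bound for primes was known for almost all $h\le X^{2/5}$.

## 1. Introduction

Hardy and Littlewood conjectured that, for every positive integer $h$,
$$\sum_{n\le N}\Lambda(n^2+h)\sim\mathfrak S(h)N,\qquad \mathfrak S(h)=\prod_{p>2}\Big(1-\frac1{p-1}\Big(\frac{-h}{p}\Big)\Big).\tag{1.1}$$
The case $h=1$ is the quantitative form of Landau's first problem, and no case is known. One therefore tries to prove (1.1) for almost all $h\le H$, with $H$ as small as possible in terms of $X=N^2$.

Baier and Zhao [BZ] did this for $H\ge X^{1/2+\varepsilon}$. Suzuki [S] reached the corresponding threshold $X^{1-1/k+\varepsilon}$ for primes $p^k+h$. He also describes the earlier work of Mikawa, Perelli–Pintz and Perelli–Zaccagnini on sums of a prime and a power. Below $X^{1-1/k}$, the intervals $[n^k,n^k+H]$ cover only a thin set of integers.

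For $n^2+h$, this threshold was recently crossed by Grimmelt, Merikoski, Pandey and Pascadi [GMPP]. They prove (1.1) and Möbius cancellation for almost all $h\le X^{1/2-o(1)}$, and a lower bound of the right order for almost all $h\le X^{2/5}$. They describe the exponent $1/3$ as a hard barrier for their method. We obtain the full asymptotic formula beyond that barrier.

**Theorem.** *Let $\varepsilon>0$ and*
$$\mathcal E(N,H)=\sum_{h\le H}\Big|\sum_{n\le N}\Lambda(n^2+h)-\mathfrak S(h)N\Big|+\sum_{h\le H}\Big|\sum_{n\le N}\mu(n^2+h)\Big|.$$

*(a) Uniformly for $N^{5/8+\varepsilon}\le H\le N$, we have $\mathcal E(N,H)=o(HN)$.*

*(b) For $N^{2/3+\varepsilon}\le H\le N$ and every $C>0$, we have $\mathcal E(N,H)\ll_{\varepsilon,C}HN(\log N)^{-C}$.*

The quantity $\mathfrak S(h)^{-1}\asymp L(1,(\frac{-4h}{\cdot}))$ has bounded mean. So (a) gives (1.1) for all but $o(H)$ values of $h\le H=X^{5/16+\varepsilon}$. For $H\ge X^{1/3+\varepsilon}$, part (b) saves any power of $\log X$ in both the error term and the exceptional set. The results are unconditional, but the constants are ineffective. We do not treat higher degrees or prime values of $n$.

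The proof rests on three new estimates. Up to factors $N^\eta$, their ranges are as follows.

| Equation | Range in [GMPP] | Range here |
|---|---|---|
| $ab=n^2+h$, $a\asymp A$, arbitrary coefficients | $N/H<A<H^{1/2}$ | $N/H<A<H$ (§4) |
| the same, with $b\asymp B$ near $N$ | none | $N<B<(HN)^{2/3}$ (§5) |
| $ruv=n^2+h$, $r\asymp R$, $u,v$ smooth | $R<N^{1/2}$ | $R<\min(N^{3/4},NH^{-1/3})$ (§6) |

In §4, after the same first application of Cauchy's inequality as in [GMPP], we find a Heisenberg group acting on the variables. Each of its two generating families fixes one of the two shifts $h_1,h_2$, and their commutators translate the shifts. The argument is a quantitative form of the Mautner phenomenon from ergodic theory.

In §5 we keep $a$ and $h$ outside Cauchy's inequality, as in the factorable Type I estimate of [GMPP], and reduce to exponential sums with monomials. In §6 we cover the solutions by line segments. Linnik's basic lemma then shows that $h$ runs, along these segments, through a large part of all quadratic progressions.

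## 2. Notation and tools

Except in the reduction in §8, $N$ is large and
$$N^{5/8}\le H\le N^{1+o(1)}.$$
We write $A\prec B$ for $|A|\le N^{o(1)}B$. *Negligible* means $O_C(N^{-C})$ for every $C$. The parameters $\varepsilon,\eta,\sigma$ are small, positive and fixed, and $\kappa$ denotes a positive constant depending only on them. We put $e(x)=e^{2\pi ix}$. Fourier transforms use $e(-\vartheta x)$, and $\sum^*$ runs over reduced residues.

A sequence *has scale* $A$ if it is $\prec1$ and supported on positive integers $a\asymp A$. It is *smooth* if it is the restriction of a function $g$ supported on $x\asymp A$ with $g^{(k)}\prec A^{-k}$ for every $k$. The letter $f$ denotes a sequence of scale $N^2$, the symbol $*$ is Dirichlet convolution, and
$$\Psi_f(h)=\sum_{n\ge1}f(n^2+h).$$

Let $\rho_h(a)$ count the roots of $\nu^2+h\equiv0\pmod a$. For $a\le N^{O(1)}$, with $d^2$ the largest square dividing $(a,h)$, we have the standard bounds
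$$\rho_h(a)\prec d,\qquad \sum_{0<|h|\le K}\rho_h(a)\prec K.\tag{2.1}$$

Besides textbook results (the large sieve, upper bound sieves, Siegel–Walfisz and Minkowski's theorems), we use three lemmas.

**Lemma 1.** *If $|x_{j,a}|\le1$ and $F=|\xi|J\sqrt{AB}\gg1$, then*
$$\Big|\sum_{j\asymp J}\sum_{a\asymp A}\sum_{b\asymp B}x_{j,a}y_b\,e(\xi j\sqrt{ab})\Big|^2\ll JA\Big(1+\frac{JA}F\Big)(F+B)\log(2JA)\sum_b|y_b|^2.$$

*Proof.* Apply the double large sieve [FI, Proposition 1] to the points $\xi j\sqrt a$ and $\sqrt b$. The left side is
$$\ll F\cdot\#\{(j,j',a,a'):|j/j'-\sqrt{a'/a}|\ll1/F\}\cdot\sum_{|b-b'|\ll B/F}|y_by_{b'}|.$$
By [FI, Lemma 1], the count is $\ll JA\log(2JA)+J^2A^2/F$. ∎

**Lemma 2.** *For $K,D\ge1$ and $|y_d|\le1$,*
$$\sum_{h\le K}\Big|\sum_{d\le D,\ d\text{ odd}}y_d\Big(\frac{-h}d\Big)\Big|\ll KD\min(K,D)^{-1/3}.$$

*Proof.* Heath-Brown [HB, Corollary 4] gives the bound $(KD)^{1+\eta}\min(K,D)^{-1/2}$. This suffices for $D^{1/3}\le K\le D^3$. Otherwise, view the sum as a bilinear form and apply Cauchy's inequality in the longer variable, bounding each nonprincipal character sum by its modulus. ∎

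**Lemma 3** (Linnik's basic lemma, in the form of [ELMV, Proposition 3.4]). *Fix a nondegenerate integral ternary quadratic form $\mathcal Q$. Let $hx^2+sxy+Dy^2$ be a nondegenerate integral binary form, and let $d^2$ be the largest square dividing $(h,s,D)$. Modulo $\mathrm{SO}_{\mathcal Q}(\mathbb Z)$, the number of embeddings of this form in $(\mathbb Z^3,\mathcal Q)$ is $\ll_{\mathcal Q,\eta} d\max(|h|,|s|,|D|)^\eta$.*

## 3. The circle method in the shift

Define
$$\mathfrak s_f(u/q)=\Big(\frac1q\sum_{\nu\bmod q}e(u\nu^2/q)\Big)\sum_m\frac{f(m)}{2\sqrt m}e(-um/q),$$
$$M_f(h;P)=\sum_{q\le P}\ \sum_{u\bmod q}^*\mathfrak s_f(u/q)e(uh/q).$$
The bound for Gauss sums and the large sieve give
$$\sum_{q\le N}\ \sum_{u\bmod q}^* q|\mathfrak s_f(u/q)|^2\ll\|f\|_2^2.\tag{3.1}$$
Hence, by the dual large sieve, for $1\le P\le H^{1/3}$,
$$\sum_{h\le 3H}|M_f(h;H^{1/3})-M_f(h;P)|^2\ll H\|f\|_2^2/P.\tag{3.2}$$

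Call $f$ **regular** if
$$\sum_{H<h\le2H}|\Psi_f(h)-M_f(h;H^{1/3})|^2\ll HN^{2-\kappa}.$$
This property is preserved by sums and integrals of total mass $\prec1$.

Fix a smooth function $0\le W\le1$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Put
$$F_f(\vartheta)=\sum_hW(h/H)\Psi_f(h)e(-\vartheta h),$$
$$\mathfrak M(P)=\{\vartheta:\|q\vartheta\|\le P/H\text{ for some }q\le P\}.$$
The next lemma is in the spirit of the work of Balog [Ba] and Harman [Ha] on $\sqrt p$ modulo one.

**Lemma 4.** *Let $f=\alpha*\beta$, with scales $A\ll N$ and $B=N^2/A$. Let $(u,q)=1$, $q\le P\le H^{1/3}$ and $|\zeta|\le P/(qH)$. Then*
$$\big|F_f(u/q+\zeta)-\mathfrak s_f(u/q)H\widehat W(H\zeta)\big|^2\prec H^2N^2P^2\Big(\frac N{H^2}+\frac N{HA}\Big).$$
*If $\beta$ is smooth, $A\le N^{1/2}$ and $P\le N^{1/100}$, the term $N/(HA)$ may be omitted.*

*Proof.* Write $h=m-n^2$. In $W(h/H)e(-\zeta h)$, replace $h$ by $2\sqrt m(\sqrt m-n)=h+O(H^2/N^2)$. The total error is $\prec PH^2/N$, which is acceptable. Poisson summation in $n$ modulo $q$ then gives
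$$\sum_jG_j\sum_m\frac{Hf(m)}{2\sqrt m}\,e\Big(-\frac{um+j\sqrt m}q\Big)\widehat W\Big(H\zeta-\frac{jH}{2q\sqrt m}\Big),$$
where $G_j=q^{-1}\sum_{\nu\bmod q}e((u\nu^2+j\nu)/q)\ll q^{-1/2}$. The term $j=0$ is the main term. Up to a negligible error, the others lie in dyadic ranges $\pm j\asymp J\prec PN/H$.

Restrict $y\mapsto\widehat W(H\zeta-y)$ smoothly to a dyadic range $\pm y\asymp y_0$, and view it as a function of $\log|y|$. Its $L^2$ norm is $\ll(1+y_0)^{-1/2}$, and that of its derivative is $\ll(1+y_0)^{1/2}$. Its Mellin transform therefore has bounded $L^1$ norm, so we may separate $j$ from $m$ in $\widehat W$ at bounded cost.

Write $m=ab$ and split $b$ into classes modulo $q$. Apply Cauchy's inequality over the classes, and then Lemma 1 with $F=JN/q$. The square of the contribution of the range $J$ is
$$\prec H^2J(1+qA/N)(JN/q+B)\ll H^2J(JN+qB).$$
This proves the first claim.

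Under the extra hypotheses, $|j|A/N\prec PA/H\le N^{-1/10}$. For $j\ne0$, the derivative of the phase in $b$ is then at distance $\gg |j|N/(qB)$ from the integers. The $k$-th derivative of the amplitude is $\prec(P/B)^k$. Poisson summation and integration by parts show that the sum over $b$ is negligible. ∎

A **$P$-test** is a sequence $c$ supported in $[H/2,3H]$ such that $\|c\|_2^2\le H$ and $\widehat c(\vartheta)\ll N^{-100}$ on $\mathfrak M(P)$. Put
$$\Sigma=\Sigma(f,c)=\sum_hc(h)\Psi_f(h).$$

**Lemma 5.** *Let $f=\alpha*\beta$ be as in Lemma 4, and let $P\ge N^\kappa$. Assume either that*
$$P^4\Big(\frac N{H^2}+\frac N{HA}\Big)\ll N^{-\kappa},\tag{3.3}$$
*or that $\beta$ is smooth, $A\le N^{1/2}$ and $P\le N^{1/200}$. If $\Sigma(f,c)\ll HN^{1-\kappa}$ for every $P$-test $c$, then $f$ is regular.*

*Proof.* Let $P'=PN^\gamma$ with $\gamma>0$ small. Either assumption implies $P'\le H^{1/3}$. Let $\mathfrak m$ be the complement of $\mathfrak M(P')$.

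Choose $c_0$ with $\|c_0\|_2^2=H$ and $\widehat{c_0}$ proportional to $F_f1_{\mathfrak m}$. The sets $\mathfrak m$ and $\mathfrak M(P)$ are at distance $\gg N^\gamma/H$, so $W(h/H)\overline{c_0(h)}$ is a $P$-test. Parseval's identity gives $\int_{\mathfrak m}|F_f|^2\ll HN^{2-2\kappa}$.

Let $F^0$ be the Fourier transform of $W(h/H)M_f(h;P')$. Up to a negligible error, $F^0(u/q+\zeta)=\mathfrak s_f(u/q)H\widehat W(H\zeta)$, where $u/q$ is the nearest fraction with $q\le P'$. By (3.1), $\int_{\mathfrak m}|F^0|^2\prec HN^2/P'$.

Finally, $\mathfrak M(P')$ has measure $\ll P'^2/H$. So Lemma 4 gives a power saving over $HN^2$ for $\int_{\mathfrak M(P')}|F_f-F^0|^2$. Parseval's identity and (3.2) finish the proof. ∎

We regard $\Sigma$ as a sum over solutions of an equation such as $ab=n^2+h$. Each $h$ has $\prec N$ solutions. By Cauchy's inequality, any set of $\prec\Delta HN$ solutions contributes $\prec\Delta^{1/2}HN$. We may therefore **discard** such a set when $\Delta\le N^{-\kappa}$.

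**Lemma 6.** *Let $c$ be a $P$-test, let $1\le K,S\le N^2$ and $D$ be integers, and put*
$$c_K^*(h,s,D)=\frac1K\max_{K'\le K}\Big|\sum_{1\le k\le K'}c(h+sk+Dk^2)\Big|.$$
*Then*
$$\sum_{|s|\le S}\sum_{h\in\mathbb Z}c_K^*(h,s,D)^2\prec SH\Big(\frac1K+\frac1S+\frac1P+\frac H{PKS}\Big).$$

*Proof.* Completing the sum over $k$ removes the maximum, at the cost of logarithms and a factor $e(k\phi)$. Majorize the range of $s$ by a Fejér kernel and apply Parseval's identity in $h$. We obtain the bound
$$\prec\frac SK\int_0^1|\widehat c(\vartheta)|^2\,\#\{|l|<K:\|l\vartheta\|\le1/S\}\,d\vartheta.$$
For $\vartheta\notin\mathfrak M(P)$, Dirichlet's theorem gives a reduced fraction $u/q$ with $P<q\le H/P$ and $|\vartheta-u/q|\le q^{-2}$. The count is then $\ll(K/q+1)(q/S+1)$. ∎

## 4. A Type II estimate from the Heisenberg group

**Proposition 7.** *If $f=\alpha*\beta$ with scales $A$ and $B=N^2/A$, and $N^{1+\eta}/H\le A\le HN^{-\eta}$, then $f$ is regular.*

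*Proof.* Put
$$T=N/A,\qquad\delta=H/N,\qquad L=T\delta=H/A,\qquad\tau=N^{-\eta/100}.$$
Then $L,A\delta\ge N^\eta$ and $A,T\ge N^{\eta/2}$. Condition (3.3) holds with $P=\tau^{-3}$. Let $c$ be a $P$-test.

By (2.1), we may discard those $a$ that are divisible by a square $d^2$ with $d>\tau^{-1/8}$. The remaining $a$ satisfy $\rho_h(a)\prec\tau^{-1/8}$ for all $h$.

**Step 1: Cauchy's inequality.** Fix $a_1,a_2\asymp A$. For $p=(b,n_1,n_2)\in\mathbb Z^3$ put $h_i=a_ib-n_i^2$ and
$$\chi(p)=w(b/B)\,w_1(h_1/H)\,w_1(h_2/H)\,1_{n_1,n_2>0},\qquad F_i(p)=\chi(p)c(h_i).$$
Here $w\in C_c^\infty(0,\infty)$ and $w_1\in C_c^\infty(\mathbb R)$ are fixed real cutoffs, with $w(b/B)=1$ on the support of $\beta$ and $w_1=1$ on $[-3,3]$. Cauchy's inequality in $b$ gives
$$|\Sigma|^2\prec B\sum_{a_1,a_2}|\langle F_1,F_2\rangle|,$$
with the inner product of $\ell^2(\mathbb Z^3)$. Since $BA^2HL=H^2N^2$, it suffices to prove
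$$\sum_{a_1,a_2}|\langle F_1,F_2\rangle|\prec\tau^{1/8}A^2HL.\tag{4.1}$$

Put $\omega=\sqrt{a_1a_2}$, and give $\mathbb R^2$ the norm
$$|(t,m)|_*=\max(|t|/T,\ |m-t\omega|/\delta).$$
Its unit ball has area $4L$. So the successive minima $\lambda_1\le\lambda_2$ of $\mathbb Z^2$ satisfy $\lambda_1\lambda_2\asymp1/L$.

Let $\Omega$ be the set of $p$ with $b\asymp B$, $n_1,n_2>0$ and $h_1,h_2\ll H$, with constants more generous than those of the support of $\chi$. On $\Omega$ we have $n_i=\sqrt{a_ib}+O(\delta)$, and so
$$n_2=n_1\omega/a_1+O(\delta).\tag{4.2}$$
Suppose two points of $\Omega$ have the same $h_1$ and the same $n_1$ modulo $a_1$. By (4.2), their coordinates $(n_1,n_2)$ differ by $(a_1t,m)$ with $|(t,m)|_*\ll1$. The same reasoning applies to $h_2$. Hence, for every $h$,
$$\#\{p\in\Omega:h_i=h\}\prec\tau^{-1/8}(L+1/\lambda_1).\tag{4.3}$$

**Step 2: bad pairs.** Call $(a_1,a_2)$ *bad* if $\lambda_2>\tau^2$. Then $\lambda_1\le\lambda_0$, where $\lambda_0\asymp\tau^{-2}/L$. We claim that, for $\lambda\le\lambda_0$,
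$$\#\{(a_1,a_2):\lambda_1\le\lambda\}\prec A+\lambda^2LA^2.\tag{4.4}$$

Since $\lambda\delta<1$, a nonzero integer vector of norm at most $\lambda$ has, up to sign, $1\le t\le\lambda T\le A$. The integer $k=t^2a_1a_2-m^2$ is $\ll\lambda\delta tA$. If $k=0$, then $a_1a_2$ is a square, which allows $\prec A$ pairs. For given $t$ and $k\ne0$, there are $\ll\rho_k(t^2)A/t$ choices of $m\ll tA$, and each determines $a_1a_2$. Summing over $k$ by (2.1), and then over $t$, proves (4.4).

Bad pairs have $\lambda_1\ge1/T$. By (4.3) and (4.4), used dyadically, their contribution to (4.1) is
$$\prec\tau^{-1/8}H\sum_{\text{bad}}(L+1/\lambda_1)\prec\tau^{-1/8}A^2HL\Big(\frac1A+\frac{\tau^{-4}}L+\frac1{A\delta}\Big),$$
which is acceptable.

**Step 3: the group action.** Fix a pair that is not bad, and put $E=\tau^{-1/8}HL$. By (4.3), $\sum_{p\in\Omega}|c(h_i)|^2\prec E$. Define two actions of $\mathbb Z^2$ on $\mathbb Z^3$:
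$$\begin{aligned}X_{(t,m)}(b,n_1,n_2)&=(b+2n_1t+a_1t^2,\ n_1+a_1t,\ n_2+m),\\ Y_{(t,m)}(b,n_1,n_2)&=(b+2n_2t+a_2t^2,\ n_1+m,\ n_2+a_2t).\end{aligned}$$
The first fixes $h_1$, and the second fixes $h_2$. Both commute with the translation $Z:b\mapsto b+2$, and direct substitution gives
$$X_{(t,m)}Y_{(t',m')}=Z^{tm'-t'm}\,Y_{(t',m')}X_{(t,m)}.\tag{4.5}$$

Suppose $|(t,m)|_*\ll\tau$ and $p\in\Omega$. Then $X_{(t,m)}$ changes $b$ by $O(\tau B)$ and each $n_i$ by $O(\tau N)$. By (4.2), it changes $h_2$ by
$$2(a_2n_1t-n_2m)+\omega^2t^2-m^2=(\omega t-m)(2n_2+\omega t+m)+O(A\delta|t|)\ll\tau H.$$
So it changes $\chi(p)$ by $O(\tau)$. The same holds for $Y_{(t,m)}$.

Choose a basis $\mathbf x,\mathbf y$ of $\mathbb Z^2$ with norms $\asymp\lambda_1,\lambda_2$. Choose powers of two $I\asymp\tau/\lambda_1$ and $J\asymp\tau/\lambda_2$. Then $I,J\gg1/\tau$ and $IJ\asymp\tau^2L$. Let $\mathsf X,\mathsf Y,\mathsf Z$ be the unitary operators of composition with $X_{\mathbf x},Y_{\mathbf y},Z$. We have shown that, for $|i|\le I$ and $|j|\le J$,
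$$\|\mathsf X^iF_1-F_1\|+\|\mathsf Y^jF_2-F_2\|\prec\tau E^{1/2},\qquad \mathsf X^{-i}\mathsf Y^j\mathsf X^i=\mathsf Z^{\pm ij}\mathsf Y^j.\tag{4.6}$$

**Step 4: using the commutator.** Replace $F_2$ by the average of $\mathsf Y^jF_2$ over $1\le j\le J$. Move this average onto $F_1$ and apply Cauchy's inequality:
$$|\langle F_1,F_2\rangle|^2\prec\tau E^2+\frac EJ\sum_{0<|j|<J}|\langle\mathsf Y^jF_1,F_1\rangle|.$$
By (4.6), up to an error $\prec\tau E$, the last inner product equals
$$\langle\mathsf Y^j\mathsf X^iF_1,\mathsf X^iF_1\rangle=\langle\mathsf Y^jF_1,\mathsf Z^{\mp ij}F_1\rangle$$
for every $1\le i\le I$. Averaging over $i$ gives
$$|\langle\mathsf Y^jF_1,F_1\rangle|\prec\tau E+E^{1/2}\Big\|\frac1I\sum_{i\le I}\mathsf Z^{\mp ij}F_1\Big\|.$$

The map $Z^{ij}$ adds $2a_1ij$ to $h_1$ and changes $\chi$ by $O(\tau^2)$. Using (4.3) once more, we conclude that
$$|\langle F_1,F_2\rangle|\prec E\big(\tau^{1/2}+\Delta(a_1)^{1/4}\big),\qquad\Delta(a)=\frac1{JH}\sum_{0<|j|<J}\sum_hc_I^*(h,2aj,0)^2.$$
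There are $\prec1$ possibilities for $(I,J)$. For each of them, the divisor bound and Lemma 6 with $S\asymp AJ$ give
$$\frac1A\sum_{a\asymp A}\Delta(a)\prec\frac1I+\frac1{AJ}+\frac1P+\frac L{PIJ}\ll\tau.$$
Hölder's inequality now gives (4.1), and Lemma 5 applies. ∎

## 5. Type I sums, and Type II sums near the middle

We first need a version of the Type I estimate of [GMPP] that allows additive twists.

**Lemma 8.** *Let $\alpha$ have scale $A$ and put $B=N^2/A$. Let $\beta(b)=g(b)e(ub/q)$, where $g$ is supported on $x\asymp B$ and $g^{(k)}\prec D^{-k}$ for all $k$. Suppose $qN^{1+\eta}\le D\ll B$. If $c$ is a $P$-test with $P=N^{1/200}$, then*
$$\Sigma(\alpha*\beta,c)\prec q^2HNP^{-1/80}.$$
*In particular, $\alpha*g$ is regular if $g$ is smooth of scale at least $N^{1+\eta}$.*

*Proof.* Put $Y=P^{1/20}$. We may assume $q\le Y$. Write $a=a_0a_1$, where $a_1$ is the product of the primes $p\nmid2q$ that divide $a$ exactly once. There are $\prec AY^{-1/2}$ values of $a$ with $a_0>Y$. Discarding them costs $\prec HNY^{-1/4}$.

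Apply Poisson summation in $n$ modulo $aq$. The function $g((x^2+h)/a)$ varies on the scale $AD/N\gg aqN^\eta$, so only the zero frequency matters. By the Chinese remainder theorem, up to an error $\prec1$,
$$\Psi_{\alpha*\beta}(h)=\sum_a\frac{\alpha(a)}a\,\theta_a(h)\rho_h(a_1)\int_0^\infty g(x^2/a)\,dx,$$
where
$$\theta_a(h)=\frac1q\sum_{\substack{\nu\bmod a_0q\\ a_0\mid\nu^2+h}}e\Big(\frac{u\overline{a_1}(\nu^2+h)}{a_0q}\Big).$$
The function $\theta_a$ is bounded by $Y$ and has period $a_0q$. It depends only on $a_0$ and on $a_1$ modulo $q$, so there are at most $qY$ such functions.

Insert $\rho_h(a_1)=\sum_{d\mid a_1}(\frac{-h}d)$. Each term with $d\le P/(qY)$ has period at most $P$ in $h$. Since $c$ is a $P$-test, these terms contribute $O(1)$ in total.

For each function $\theta$, the remaining terms have the form $\theta(h)\sum_{d>P/(qY)}y_d(\frac{-h}d)$ with $y_d\prec N/d$. The sum over $d$ is $\prec N$ pointwise. By Lemma 2, its mean square is therefore $\prec N^2(qY/P)^{1/3}$. The total contribution is $\prec qY^2HN(qY/P)^{1/6}$, which is acceptable.

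The last assertion follows from Lemma 5, since (3.3) holds when $A\ge N^{1/2}$. ∎

**Proposition 9.** *If $f=\alpha*\beta$ with scales $A$ and $B=N^2/A$, and $N^{1+\eta}\le B\le(HN)^{2/3}N^{-\eta}$, then $f$ is regular.*

*Proof.* Condition (3.3) holds with $P=N^{1/200}$. Let $c$ be a $P$-test. Put $Q=N^\gamma$, with $\gamma$ sufficiently small in terms of $\eta$, and put $D=NQ^2$ and $S=\lceil Q^6\rceil$.

**Step 1: removing the structured part of $\beta$.** Take a smooth $\phi$ with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$, and define
$$\beta^\sharp(b)=\sum_{q\le Q}\ \sum_{u\bmod q}^*e(ub/q)\,\frac1D\sum_{b'}\beta(b')e(-ub'/q)\,\widehat\phi\Big(\frac{b'-b}D\Big).$$
Its Fourier transform is $\widehat\beta(\xi)\sum_{u/q}\phi(D(\xi-u/q))$. Truncate $\beta^\sharp$ smoothly to $b\asymp B$, which changes it negligibly. By Lemma 8,
$$\Sigma(\alpha*\beta^\sharp,c)\prec Q^4HNP^{-1/80}.$$

The remainder $\beta^\flat=\beta-\beta^\sharp$ satisfies $\beta^\flat\prec Q^2$ and $\|\beta^\flat\|_2^2\prec B$. Its Fourier transform is negligible within $1/D$ of any fraction with denominator at most $Q$.

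**Step 2: differencing.** For fixed $a,h$, let $z(n)=\beta^\flat((n^2+h)/a)$ if $n>0$ and $a\mid n^2+h$, and let $z(n)=0$ otherwise. Replace $z(n)$ by the average of $z(n+2as)$ over $1\le s\le S$, and apply Cauchy's inequality in $(a,h,n)$. With a suitable nonnegative $w\in C_c^\infty(0,\infty)$, this gives
$$|\Sigma(\alpha*\beta^\flat,c)|^2\prec\frac{HN}S\sum_{0\le s<S}|V_s|,\tag{5.1}$$
$$V_s=\sum_{a,h}w(a/A)w(h/H)\sum_nz(n)\overline{z(n+2as)}.$$
Trivially $V_0\prec Q^4HN$.

For $s\ge1$ put $b=(n^2+h)/a$, $y=n+as$ and $b'=b+4sy$. The product of the two values of $z$ is then $\beta^\flat(b)\overline{\beta^\flat(b')}$. Since $|n|\asymp N$ and $as=o(N)$, the condition $n>0$ is equivalent to $y>0$. Moreover,
$$h=ab-(y-as)^2=s^2(a-a_-)(a_+-a),\qquad a_\pm=\frac{(\sqrt{b'}\pm\sqrt b)^2}{4s^2}.$$
Here $a_+\asymp B/s^2$ is much larger than $A$. So $h\asymp H$ is equivalent to $a-a_-\asymp H/B$, and then
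$$h=\sqrt{bb'}(a-a_-)+O(s^2H^2/B^2).$$

We may thus replace the weight by $w(a_-/A)\,w(\sqrt{bb'}(a-a_-)/H)$, with a total error $\prec Q^4HN^{1/2}$. Poisson summation in $a$ turns $V_s$ into
$$\sum_{\substack{b<b'\\4s\mid b'-b}}\beta^\flat(b)\overline{\beta^\flat(b')}\,w\Big(\frac{a_-}A\Big)\frac H{\sqrt{bb'}}\sum_j\widehat w\Big(\frac{jH}{\sqrt{bb'}}\Big)e(-ja_-).$$

**Step 3: the terms $j\ne0$.** It suffices to treat dyadic ranges $\pm j\asymp J\prec B/H$. We separate the variables as follows.

- Detect $4s\mid b'-b$ by additive characters.
- The factor $1_{b<b'}w(a_-/A)$ is a fixed smooth compactly supported function of $(\sqrt{b'}-\sqrt b)/(2s\sqrt A)$. Apply Fourier inversion to it.
- Apply Mellin inversion to $\widehat w$.
- Split $j$ into classes modulo $4s^2$, so that $e(-j(b+b')/4s^2)$ is absorbed into the coefficients.

The first three operations have bounded cost. The remaining phase is $j\sqrt{bb'}/(2s^2)$. By Lemma 1, each class of $j$ gives $\prec(H/B)Q^4sJB^{3/2}$. The terms $j\ne0$ therefore contribute $\prec Q^4S^3B^{3/2}\ll HN/Q$ to $V_s$.

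**Step 4: the term $j=0$.** Since $a_-=4y^2/(\sqrt b+\sqrt{b'})^2$, the weight has the form $(H/B)\Phi(y/N,b/B,b'/B)$. Here $\Phi$ is smooth, compactly supported and independent of $s$.

Apply Fourier inversion in the last two variables, truncated at frequency $Q$. We are left with an average, of bounded mass, of expressions
$$\frac HB\int_0^1\widehat{\beta^\flat}(\xi+t/B)\,\overline{\widehat{\beta^\flat}(\xi+t'/B)}\,\sum_y\Phi_{t,t'}(y/N)e(-4sy\xi)\,d\xi,$$
where $|t|,|t'|\le Q$ and the functions $\Phi_{t,t'}$ are uniformly smooth. The sum over $y$ is $\ll N$, and it is negligible unless $\|4s\xi\|\le Q/N$. By Step 1, we may also assume that $\xi$ is at distance at least $1/(2D)$ from all fractions with denominator at most $Q$.

Fix such a $\xi$. All $1\le s<S$ with $\|4s\xi\|\le Q/N$ give the same reduced approximating fraction $u/q$, because $S^2Q=o(N)$. They satisfy $q\mid4s$ and $4s|\xi-u/q|\le Q/N$. If $q>Q$, there are $\ll S/Q$ such $s$. If $q\le Q$, then $s\le Q^3$. By Parseval's identity, the term $j=0$ contributes $\prec HN/Q$ on average over $s$.

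Thus (5.1) is $\prec H^2N^2/Q$, and Lemma 5 applies. ∎

## 6. Two smooth variables

**Proposition 10.** *Let $f=\alpha*g_1*g_2$, where $\alpha$ has scale $R$ and $g_1,g_2$ are smooth. If $R^4\le N^{3-\eta}$ and $R^3H\le N^{3-\eta}$, then $f$ is regular.*

*Proof.* Let $U\le V$ be the scales of $g_1,g_2$. Put $Y=N^\gamma$, with $\gamma$ sufficiently small in terms of $\eta$. By Lemma 8 we may assume $V\le NY$, so that $A:=RU\gg N/Y$. Also $V\gg N/\sqrt R$, so both $A$ and $V$ exceed $\sqrt H$. Put
$$G=N/\sqrt H,\qquad P=(1+R/G)N^{\eta/100}.$$
In Lemma 5, take as first factor the one of scale $\max(R,U)$, which is $\gg(N/Y)^{1/2}$ and $\ll N$. The left side of (3.3) is then
$$\ll N^{\eta/25}\big(YN^{-1/8}+R^4/N^3+R^3H/N^3\big).$$
So (3.3) holds, and it remains to bound $\Sigma$ for a $P$-test $c$.

Below, $C$ is a large absolute constant, and exponents $O(1)$ are absolute. Until Step 4 they do not depend on $C$.

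**Step 1: reduction of forms.** Write $[a,n,b]$ for the form $ax^2+2nxy+by^2$, of determinant $ab-n^2$. A solution of $ruv=n^2+h$ gives the positive forms $[ru,\pm n,v]$ of determinant $h$. Each equals $Q\circ M$, with $Q$ reduced and $M\in\mathrm{SL}_2(\mathbb Z)$. If $\mathbf v,\mathbf w$ are the columns of $M$, then $Q(\mathbf v)\asymp A$ and $Q(\mathbf w)\asymp V$.

For each $Q$ there are $\ll G$ such matrices. Indeed, let $A_1\le A_2$ be the numbers $A,V$ in increasing order. There are $\ll1+A_1/\sqrt H$ primitive vectors at which $Q\asymp A_1$, and each has $\ll\sqrt{A_2/A_1}$ admissible completions.

Among the reduced forms with determinant $\asymp H$, only $O(H^{3/2}/Y)$ lie outside the convex set
$$\mathcal F=\{[a,n,b]:|2n|<a<b,\ a\ge\sqrt H/Y\}.$$
We discard the corresponding $\prec HN/Y$ solutions. For $Q\in\mathcal F$, the matrix $M$ is unique up to sign.

Call $Q$ *balanced* if $\det Q\asymp H$ and
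$$Y^{-1}\sqrt H\,|\mathbf x|^2\ll Q(\mathbf x)\ll Y\sqrt H\,|\mathbf x|^2\quad\text{for all }\mathbf x.$$
The remaining forms are balanced. So the remaining matrices lie in a set $\mathcal G$ on which $|\mathbf v|^2=Y^{O(1)}A/\sqrt H$ and $|\mathbf w|^2=Y^{O(1)}V/\sqrt H$. The count above gives $|\mathcal G|\ll Y^{O(1)}G$. Since $V\ll Y^2A$, each $\mathbf v$ occurs in $\mathcal G$ at most $Y^{O(1)}$ times. It remains to bound
$$\sum_r\alpha(r)\sum_{M\in\mathcal G}\ \sum_{Q\in\Gamma\cap\mathcal F}g_1(Q(\mathbf v)/r)\,g_2(Q(\mathbf w))\,c(\det Q),\tag{6.1}$$
where $\Gamma=\{Q\in\mathbb Z^3:r\mid Q(\mathbf v)\}$. This lattice has index $r$. It depends only on $r$ and on the class $\xi$ of $\mathbf v$ in $\mathbb P^1(\mathbb Z/r\mathbb Z)$.

**Step 2: skew lattices.** For each $(r,\xi)$, fix a shortest nonzero vector $Z\in\Gamma$. By Minkowski's theorem, $|Z|\ll R^{1/3}\le\sqrt H\,N^{-1/16}$. If $|Z|\asymp z$, the number of balanced forms in $\Gamma$ is
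$$\ll Y^3(H^{3/2}/R+H/z^2).\tag{6.2}$$

Fix $M$. By Gauss's lemma, a nonzero integral form vanishing at $\mathbf v$ has size $\gg|\mathbf v|\ge Y^{-O(1)}G^{1/2}$. This exceeds $R^{1/3}$ by a power of $N$. Hence $Z(\mathbf v)\ne0$. By the divisor bound, only $\prec z^3$ values of $r$ have $|Z|\asymp z$.

By (6.2), the pairs $(r,M)$ with $|Z|\le R^{1/3}Y^{-C}$ therefore account for $\prec Y^{O(1)-C}HN$ solutions. We discard them.

**Step 3: averaging along lines.** Put $K=\lfloor\sqrt H/(Y^2R^{1/3})\rfloor$. In (6.1), replace $Q$ by $Q+kZ$ and average over $1\le k\le K$. For balanced $Q$ we have $|kZ(\mathbf x)|\ll Q(\mathbf x)/Y$. So, after adjusting constants, all the forms that occur are balanced. Write
$$\det(Q+kZ)=h+sk+Dk^2,\qquad s\ll Y\sqrt H\,R^{1/3},\quad D\ll R^{2/3}.$$
Since $\mathcal F$ is convex, the weight $1_{\mathcal F}g_1g_2$ has total variation $\prec1$ along every line. By partial summation, (6.1) is
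$$\prec\sum_{r,\xi}\pi(r,\xi)\sum_{Q\in\Gamma\text{ balanced}}c_K^*(h,s,D),\tag{6.3}$$
where $\pi(r,\xi)$ counts the $M\in\mathcal G$ whose first column lies in the class $\xi$.

There are $\prec Y\sqrt H$ balanced forms of a given determinant, and hence $\prec Y^{O(1)}N$ triples $(r,M,Q)$ of a given determinant. Since $(c_K^*)^2\le K^{-1}\sum_k|c(\det(Q+kZ))|^2$, the sum of $(c_K^*)^2$ over all triples is $\prec Y^{O(1)}HN$. By Cauchy's inequality, the terms in which $h$ has a square divisor larger than $Y^{2C}$ contribute $\prec Y^{O(1)-C/2}HN$ to (6.3). We remove them.

In the remaining terms, $Q$ is not proportional to $Z$. Otherwise $Q=lZ$ with an integer $|l|\gg N^{1/16}$, and $l^2\mid h$. Diagonalizing $Z$ with respect to the positive form $Q$ now shows that $s^2-4hD\ne0$.

**Step 4: each progression occurs few times.** We claim that each triple $(h,s,D)$ arises from $\prec Y^{O(1)}$ of the remaining triples $(r,\xi,Q)$.

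The pair $(Q,Z)$ is an embedding of $hx^2+sxy+Dy^2$ in $(\mathbb Z^3,\det)$. The image of $\mathrm{SL}_2(\mathbb Z)$ has finite index in $\mathrm{SO}_{\det}(\mathbb Z)$. By Lemma 3, these pairs fall into $\prec Y^C$ orbits under $\mathrm{SL}_2(\mathbb Z)$. A matrix taking one balanced form to another has entries $\ll Y$, so each orbit contains $\ll Y^{O(1)}$ of our pairs.

The forms $Q$ and $Z$ have the common zero $\xi$ modulo $r$. So $r$ divides their resultant $s^2-4hD$, which leaves $\prec1$ choices for $r$. Finally, as in (2.1), $Q$ has $\prec Y^C$ zeros on $\mathbb P^1(\mathbb Z/r\mathbb Z)$. This proves the claim.

Apply Lemma 6 for each $D$, with $S\asymp Y\sqrt H\,R^{1/3}$, so that $S\ge K$ and $KS\asymp H/Y$. We get
$$\sum_{r,\xi,Q}c_K^*(h,s,D)^2\prec Y^{O(1)}RH^{3/2}(1/K+1/P).$$
Two vectors in the same class $\xi$ satisfy $r\mid\det(\mathbf v,\mathbf v')$. Treating $\mathbf v'=\pm\mathbf v$ separately, the divisor bound gives
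$$\sum_{r,\xi}\pi(r,\xi)^2\prec Y^{O(1)}(G^2+RG).$$
By (6.2), each remaining lattice contains $\ll Y^{O(1)}H^{3/2}/R$ balanced forms. Cauchy's inequality therefore bounds the square of the remaining part of (6.3) by
$$\prec Y^{O(1)}H^2N^2\Big(1+\frac RG\Big)\Big(\frac1K+\frac1P\Big)\ll Y^{O(1)}H^2N^2\Big(N^{-1/16}+\frac{R^{4/3}}N+N^{-\eta/100}\Big).$$
This saves a power of $N$ when $\gamma$ is small enough. ∎

## 7. Combining the estimates

**Lemma 11.** *Let $f$ be a convolution of boundedly many sequences of scales $N^{x_i/8}$, where $x_i\ge0$ and $\sum x_i=16$. Suppose that every factor with $x_i>1/10$ is smooth.*

*(i) If $H\ge N^{2/3+\varepsilon}$, then $f$ is regular.*

*(ii) If $N^{5/8+\varepsilon}\le H\le N^{3/4}$, then $f$ is regular, except possibly when some subsum of the $x_i$ is within $\sigma$ of $8$ and no $x_i$ lies in $[2\sigma,1/10]$.*

*Proof.* (i) Proposition 7 applies if some subsum lies in $[8/3,16/3+\varepsilon]$. Otherwise the $x_i<8/3$ have total less than $8/3$, and there are at most two other $x_i$. Then Lemma 8, or Proposition 10 with $R\le N^{1/3}$, applies.

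(ii) Proposition 7 applies if some subsum lies in $\mathcal I=[3-\varepsilon,5+\varepsilon]$. Lemma 8 or Proposition 10 applies if one or two of the $x_i$ have sum at least $10+\varepsilon$. Assume that neither happens.

At most one $x_i$ exceeds $5+\varepsilon$. Call it $\ell$, and put $\ell=0$ if there is none. Let $y_1\ge\dots\ge y_k$ be the $x_i$ lying in $(2,3-\varepsilon)$. Adding numbers $\le2$ one at a time cannot jump over $\mathcal I$. So the $x_i\le2$, together with $y_1$ if it exists, have total less than $3-\varepsilon$.

If $k\le3$, everything except $\ell$ and $y_3$ has total less than $6-2\varepsilon$, contrary to assumption. Hence $k\ge4$. Any two $y_i$ have sum greater than $4$, and hence greater than $5$. So any three have sum greater than $7.5$.

If $\ell>0$, then $y_2+y_3+y_4\le\frac34\cdot11=8.25$. If $\ell=0$, then $3k>16$, so $k\ge6$ and $y_4+y_5+y_6\le8$. In both cases some subsum $y$ satisfies $|y-8|\le1/2$.

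Since $(HN)^{2/3}\ge N^{13/12}$, Proposition 9 applies whenever $\sigma\le|y-8|\le1/2$. If $|y-8|<\sigma$ and some $x_i$ lies in $[2\sigma,1/10]$, adding or removing that $x_i$ brings the subsum into this range. ∎

## 8. Proof of the theorem

**The singular series.** Put $\chi_h=(\frac{-4h}\cdot)$ and $\mathfrak S(h;Q)=\sum_{q\le Q}\mu(q)\chi_h(q)/\varphi(q)$. For $1\le Q\le H^{1/2}$ we have
$$\sum_{h\le2H}|\mathfrak S(h)-\mathfrak S(h;Q)|\ll HQ^{-1/4}.\tag{8.1}$$
Indeed, by Siegel–Walfisz the series converges to $\mathfrak S(h)$, and the terms $q>\exp(H^{1/10})$ contribute $O(1/H)$ for each $h$. By Lemma 2, each remaining dyadic block $q\asymp D$ contributes $\ll H\min(H,D)^{-1/3}\log\log(10D)$. Summing over the blocks gives (8.1). In particular, $\mathfrak S(h)$ has bounded mean.

**Smoothing.** Let $\mathcal L$ be a large constant for part (a), and $(\log N)^C$ for part (b). Omit the terms with $h\le H/\mathcal L$ or $n\le N/\mathcal L$, and smooth the cutoff $n\le N$ over a length $N/\mathcal L$. By Brun–Titchmarsh in $h$ and (8.1), this costs $O(HN/\mathcal L)$.

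Now decompose dyadically and rename $N$, $H$ and $\varepsilon$. It suffices to prove that
$$\sum_{H<h\le2H}\Big|\Psi_{\Lambda w}(h)-\mathfrak S(h)\int\frac{w(x)}{2\sqrt x}\,dx\Big|+\sum_{H<h\le2H}|\Psi_{\mu w}(h)|\tag{8.2}$$
is $o(HN)$ in case (a), and $\ll_C HN(\log N)^{-C}$ for every $C$ in case (b). Here $0\le w\le1$ is smooth of scale $N^2$, with total variation $O(1)$, and $H\le N^{1+o(1)}$. In case (a) we may assume $H\le N^{3/4}$, since (b) covers the rest.

Let $Q$ be a large power of $\log N$. For squarefree $q$,
$$\frac1q\sum_{u\bmod q}^*\ \sum_{\nu\bmod q}e(u(\nu^2+h)/q)=\prod_{p\mid q}(\rho_h(p)-1)=\chi_h(q).$$
So Siegel–Walfisz gives, for every $C$,
$$M_{\Lambda w}(h;Q)=\mathfrak S(h;Q)\int\frac{w(x)}{2\sqrt x}\,dx+O\Big(\frac N{\log^CN}\Big),\qquad M_{\mu w}(h;Q)\ll\frac N{\log^CN}.\tag{8.3}$$

**Decomposition.** Put $z=N^{1/320}$. Let $\varpi$ be the indicator function of the integers greater than $1$ with no prime factor $\le z$. Let $\mu_z$ be the restriction of $\mu$ to integers with no prime factor $>z$. Linnik's identity and its analogue for $\mu$ state that
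$$\Lambda\varpi=\log\cdot\sum_{j\ge1}\frac{(-1)^{j-1}}j\varpi^{*j},\qquad\mu=\mu_z*\sum_{j\ge0}(-1)^j\varpi^{*j}.$$
Only boundedly many $j$ occur on the support of $w$. Replacing $\Lambda$ by $\Lambda\varpi$ affects $\prec z$ integers and is harmless. So let $f=\Lambda\varpi w$ or $f=\mu w$.

Apply a smooth dyadic partition of unity to every variable. This writes $f$ as a sum of $(\log N)^{O(1)}$ *blocks*. Each block has variables $m_1,\dots,m_j$ of sizes $X_1,\dots,X_j$, with $\prod X_i\asymp N^2$. Every variable carries the coefficient $\varpi$, except that $m_1$ carries $\mu_z$ when $f=\mu w$.

In case (a), call a block *exceptional* if some subproduct of the $X_i$ lies in $[N^{1-C_0\sigma},N^{1+C_0\sigma}]$. Here $C_0$ is a large absolute constant and $\sigma$ is small in terms of $C_0$. In case (b), no block is exceptional.

**Blocks that are not exceptional are regular.** Insert the identity $\varpi=\mu_z*1$, which is valid on integers greater than $1$. For each variable carrying $\mu_z$, list its prime factors in increasing order, and end a group as soon as its product exceeds $z$. This factors the variable uniquely into boundedly many groups, each at most $z^2=N^{1/160}$.

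The only conditions linking different groups say that the largest prime $p$ of one group is less than the smallest prime $p'$ of the next. We separate them, at logarithmic cost, using
$$1_{p<p'}=\int_0^1e((p'-p)x)\sum_{1\le l\le z}e(-lx)\,dx.$$
Localize all the new variables smoothly. Separate the smooth weights by Mellin inversion, truncated at height $N^{o(1)}$ with negligible error.

The block is now an integral, of total mass $\prec1$, of convolutions as in Lemma 11. Suppose that the exception in Lemma 11(ii) occurs. Then all the groups have size $N^{O(\sigma)}$, and some subproduct of the smooth variables has size $N^{1+O(\sigma)}$. The block is then exceptional, provided $C_0$ is large enough. Hence all other blocks are regular.

Write $f=f_0+f_1$, where $f_1$ is the sum of the exceptional blocks. Then $f_0$ is regular, and $\|f_0\|_2^2\ll N^2(\log N)^{O(1)}$ with an absolute exponent. By (3.2), if $Q$ is a large enough power of $\log N$,
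$$\sum_{H<h\le2H}|\Psi_{f_0}(h)-M_{f_0}(h;Q)|\ll HN(\log N)^{-C}.\tag{8.4}$$
In case (b) we have $f=f_0$. So (8.1), (8.3) and (8.4) prove part (b).

**Exceptional blocks.** There are $\ll\sigma(\log N)^{j-1}$ exceptional blocks with $j$ variables. Each is majorized by a convolution $f^+=\alpha*\beta$ of nonnegative sequences, where $\alpha$ has scale $A$ with $N^{1-C_0\sigma}\ll A\ll N$. The upper bound sieve gives
$$\sum_mf^+(m)\ll N^2(\log N)^{1-j}.$$
Lemma 4 with $q=P=1$ and $\zeta=0$ then gives $\sum_{H<h\le2H}\Psi_{f^+}(h)\ll HN(\log N)^{1-j}$. Therefore
$$\sum_{H<h\le2H}|\Psi_{f_1}(h)|\ll\sigma HN.\tag{8.5}$$

It remains to bound $M_{f_1}$. Every exceptional block has a variable carrying $\varpi$. Apply Siegel–Walfisz to the largest prime factor of that variable. For $q\le Q$, this replaces $e(-um/q)$ in the definition of $\mathfrak s_{f_1}(u/q)$ by $c_q(m_1)/\varphi(q)$, where $c_q$ is the Ramanujan sum. The error is $\ll N(\log N)^{-C}$ for every $C$.

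Now $|c_q(m_1)|\le(q,m_1)$. This equals $1$ when $m_1$ carries $\varpi$. When $m_1$ carries $\mu_z$, we use that its mean over $m_1\asymp X_1$ is $O(d(q))$, where $d$ is the divisor function. Hence
$$\mathfrak s_{f_1}(u/q)\ll\sigma N\frac{d(q)}{q^{1/2}\varphi(q)}\qquad(q\le Q).$$
Since $\sum_qd(q)^2/(q\varphi(q))$ converges, the large sieve gives
$$\sum_{H<h\le2H}|M_{f_1}(h;Q)|\ll\sigma HN.\tag{8.6}$$

By (8.1) and (8.3)–(8.6), the quantity (8.2) is $O(\sigma HN)$ for all $N$ large in terms of $\sigma$, with an implied constant independent of $\sigma$. Letting $\sigma\to0$, and then $\mathcal L\to\infty$, proves part (a). ∎
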